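\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qp}{\Q_p}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\sA}{\mathscr A}
\newcommand{\sL}{\mathscr L}
\newcommand{\sO}{\mathscr O}
\newcommand{\sV}{\mathscr V}
\newcommand{\bA}{\mathbf A}
\newcommand{\bff}{\mathbf f}
\newcommand{\bw}{\mathbf w}
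\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bY}{\mathbf Y}
\DeclareMathOperator{\Crys}{Crys}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Transcendence of maximal crystalline subspaces]{Semistable abelian varieties and the transcendence of maximal crystalline subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a simple abelian variety of dimension $g$ over $\Qbar$ whose semistable reduction at a place above $p$ has toric rank $t$. We prove that the $p$-adic monodromy operator has rank at least $(t/2g)\dim U$ on every $\Qbar$-subspace $U$ of $H^1_{\dR}(A)$. This bound is optimal, and it has a variant over fields of transcendence degree one. We deduce that the monodromy filtration on the cohomology of any abelian variety is semistable over $\Qbar$ in every degree, and that for $0<t<g$ the maximal crystalline subspace of $H^1_{\dR}(A)$ cannot be defined over a field of transcendence degree less than two. The proof compares algebraic functions with Laurent series on jets at the torsion points of the universal vector extension.
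\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and an embedding $\Qbar\subset\Qpbar$, and let $A$ be an abelian variety of dimension $g$ over $\Qbar$. Choose a finite extension $K/\Qp$ over which $A$ has a model $A_K$ with split semistable reduction. Write $\widetilde A$ for its Raynaud extension and $t$ for its toric rank. We study how the crystalline part of the cohomology of $A$ sits relative to the de Rham classes defined over $\Qbar$. As a local object, the crystalline part is well understood.

\begin{proposition}[Coleman--Iovita \cite{CI}; Gunton \cite{Gu}]\label{intro-local}
The maximal crystalline submodule of $T_pA_K$ is $T_p\widetilde A_K$. In particular, it has corank $t$.
\end{proposition}

Gunton also determines the maximal $1$-crystalline submodule of each $A_K[p^m]$, and recovers from these the $p$-part of the N\'eron component group. All of these objects are governed by the monodromy pairing. On the de Rham side the same pairing gives the monodromy operator $N$ of $H^1_{\dR}(A)\otimes\Qpbar$, and the maximal crystalline subrepresentation of $H^1_{\text{\'et}}$ gives the subspace
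\[
 \Crys(A):=\ker N\subset H^1_{\dR}(A)\otimes\Qpbar
\]
of codimension $t$.

The local theory does not see the $\Qbar$-structure $H^1_{\dR}(A)$. The position of $\Crys(A)$ relative to this structure is recorded by a $2g\times t$ matrix of $p$-adic periods, and one expects this position to be as generic as the geometry of $A$ permits. For a subspace $U$ of $H^1_{\dR}(A)\otimes\Qpbar$, let $\theta(U)$ be the transcendence degree of its field of definition. Our first result is the following.

\begin{theorem}[Theorem \ref{thm-rank}]\label{intro-rank}
Suppose $A$ is simple. Every subspace $U\subset H^1_{\dR}(A)\otimes\Qpbar$ satisfies
\[
 \dim N(U)\ \geq\ t\left(\frac{\dim U}{2g}-\frac{\theta(U)}{2}\right).
\]
\end{theorem}

For $\theta(U)=0$, this says that no subspace defined over $\Qbar$ has a larger proportion of crystalline classes than the whole cohomology. Equality can occur for proper subspaces (Remark \ref{sharp}). The theorem asserts that certain determinants of periods do not vanish. It would not follow from linear independence of the periods, since a matrix with linearly independent entries may have rank one. Because it controls subspaces of every dimension, it can be combined with tensor operations, and so it has consequences beyond degree one.

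\begin{theorem}[Corollary \ref{cor-trdeg}, Theorems \ref{thm-semistable} and \ref{thm-lefschetz}]\label{intro-consequences}
Let $A$ be an abelian variety over $\Qbar$.
\begin{enumerate}[(i)]
\item If $A$ is simple and $0<t<g$, then $\theta(\Crys(A))\geq 2$.
\item For every $n$, the monodromy filtration $M_\bullet$ of $H^n_{\dR}(A)\otimes\Qpbar$, centered at $0$, is semistable over $\Qbar$: every $\Qbar$-subspace $U\subset H^n_{\dR}(A)$ satisfies
\[
 \sum_j j\dim\gr^M_j(U\otimes\Qpbar)\geq 0.
\]
\item If $A$ is simple and $\gcd(t,2g)=1$, then a class in $H^2_{\dR}(A^n)$ is killed by $N$ if and only if it is a $\Qbar$-linear combination of divisor classes.
\end{enumerate}
\end{theorem}

Part (iii) detects algebraic cycles by a condition at a single prime, with no reference to Frobenius or to the Hodge filtration.

These results come from one inequality for semiabelian varieties $G$ over $\Qbar$. Let $H(G)$ be the dual of $H^1_{\dR}(G)$, and let $b(G)$ be its dimension. Let $\Lambda(G)$ be the lattice of vanishing cycles, that is, of rigid analytic homomorphisms $\Gm\to G$ over $C=\mathbb C_p$. Taking residues embeds $\Lambda(G)\otimes C$ in $H(G)\otimes C$.

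\begin{theorem}[Theorem \ref{thm-main}]\label{intro-main}
Let $\Lambda'\subset\Lambda(G)$ be a subgroup. Let $\mu$ be a real number such that $\rk(\Lambda'\cap\Lambda(G'))\leq\mu\, b(G')$ for all semiabelian subvarieties $G'\subset G$. Then every subspace $W\subset H(G)\otimes\Qpbar$ satisfies
\[
 \dim(W_C\cap\Lambda'_C)\ \leq\ \mu\dim W+\frac{\theta(W)}{2}\rk\Lambda'.
\]
\end{theorem}

Thus, among all nonzero subspaces defined over $\Qbar$, the largest proportion of $\Lambda'_C$ is found in one that comes from a semiabelian subvariety.

We outline the proof in the case $\theta(W)=0$. Put $b=b(G)$, $d=\dim W$, $s=\rk\Lambda'$ and $a=\dim(W_C\cap\Lambda'_C)$. On the universal vector extension of $G$, consider the derivatives along $W$ of order up to about $S$ at all $S$-torsion points. There are about $S^{b+d}$ of them. After a reduction step, a zero estimate shows that they determine a polynomial of degree $D$ as long as $D^b$ is somewhat smaller than $S^{b+d}$. On the other hand, along the torus attached to $\Lambda'$ such a polynomial is a Laurent series whose terms of degree much larger than $D$ are negligible. In these $s$ directions one therefore sees only about $D^s$ independent conditions, in place of $S^{s+a}$. If $a/s>d/b$, the matrix of derivatives is then $p$-adically very close to a matrix of small rank. We use all the torsion points, so the same is true of every conjugate of the matrix over a fixed number field, and the product formula gives a contradiction.

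We now describe the relation to earlier work. For Tate curves, transcendence and algebraic independence of the periods were proved by Bertrand \cite{Be1,Be2}, who exploited the slow growth of $p$-adic elliptic functions. The second result is the analogue of a theorem of Chudnovsky \cite{Chu}, and it was later strengthened by Nesterenko \cite{Ne}. In higher dimension, Flicker \cite{Fl} proved that a field attached to the abelian functions on a $p$-adic torus is transcendental, and Andr\'e \cite{An} made the vanishing cycles part of a theory of $p$-adic periods. The $p$-adic form of W\"ustholz's analytic subgroup theorem \cite{Wu}, due to Matev and to Fuchs and Pham (see \cite{FP}), concerns nonzero logarithms of algebraic points and says nothing about the periods considered here. For $\rk\Lambda'=1$ and $\theta(W)=0$, Theorem \ref{intro-main} reduces to a linear statement of W\"ustholz's type. Our concern is with the remaining cases, which are not linear.

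Several ideas in the proof are borrowed. Lower bounds for ranks of matrices of logarithms go back to Waldschmidt \cite{Wa1}, and the gain that comes from periodicity appears over $\mathbb C$ in \cite{Wa2}. The reduction step follows W\"ustholz's use of semistable pairs. The determinants are Laurent's interpolation determinants, and their use in transcendence degree one follows Roy--Waldschmidt \cite{RW} and Laurent--Roy \cite{LR}. The zero estimate is Philippon's \cite{Ph}.

Our results fall well short of a full period conjecture. They give nothing when $t=0$ or $\theta\geq2$. We also do not determine the subspaces for which equality holds in Theorem \ref{intro-rank}, and this is the reason for the coprimality hypothesis in Theorem \ref{intro-consequences}(iii).

\subsection{Notation}\label{notation}

The completion of $\Qpbar$ is $C$. We write $|\cdot|$ for its absolute value, with $|p|=1/p$, and $\|\cdot\|$ for the maximum norm on $C^n$. The complex absolute value is $|\cdot|_\infty$. The absolute logarithmic Weil height is $h$. The height of a polynomial is the height of the projective point formed by $1$ and its coefficients.

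For a $\Qbar$-vector space $V$, put $V_p=V\otimes\Qpbar$. A subscript $C$ denotes extension of scalars to $C$. For a subspace $W\subset V_p$, let $\theta(W)$ be the least transcendence degree over $\Qbar$ of a subfield of $\Qpbar$ over which $W$ is defined.

The letter $c$ denotes a positive constant, which may change from one occurrence to the next. It never depends on the parameters that tend to infinity.

\subsection{Example: Tate curves}\label{tate}

Let $q\in\Qpbar$ satisfy $0<|q|<1$, and suppose that $j(q)$ is algebraic. The Tate curve $\Gm/q^{\Z}$ has the equation $y^2=4x^3-\frac{1}{12}E_4(q)x+\frac1{216}E_6(q)$, with $dx/y=du/u$. On the annulus $|q|<|u|<1$, the Laurent series of $x$ has constant term $E_2(q)/12$. Put $\omega=\Delta(q)^{1/12}$. The coordinates $x'=\omega^{-2}x$ and $y'=\omega^{-3}y$ give a model $A_q$ over $\Qbar$. The lattice $\Lambda(A_q)$ is generated by the uniformizing map $\lambda$, and the residues of $dx'/y'$ and $x'dx'/y'$ along $\lambda$ are
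\[
 \omega\qquad\text{and}\qquad\eta=\frac{E_2(q)}{12\,\omega}.
\]
Hence $\Crys(A_q)$ is the line spanned by $\eta\,dx'/y'-\omega\,x'dx'/y'$, and Theorem \ref{intro-rank} says that $\eta/\omega$ is transcendental.

Next apply Theorem \ref{intro-main} to $G=\Gm\times A_q$ and the cycle $(\mathrm{id},\lambda)$, with $\mu=1/3$ and with $W$ the line through $(1,\omega,\eta)$. We obtain $1\leq\frac13+\frac12\theta(W)$, so $\omega$ and $\eta$ are algebraically independent. These are Bertrand's theorems. For several curves, Corollary \ref{cor-one-cycle} applied to $\Gm\times A_{q_1}\times\dots\times A_{q_n}$ gives the following.

\begin{proposition}
Let $A_{q_1},\dots,A_{q_n}$ be pairwise non-isogenous Tate curves with algebraic $j$-invariants. Over any subfield of $\Qpbar$ of transcendence degree one, the numbers $1,\omega_1,\eta_1,\dots,\omega_n,\eta_n$ span a vector space of dimension at least $n+1$.
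\end{proposition}

\section{Universal vector extensions and vanishing cycles}

We keep the notation of Section \ref{notation}. This section collects known facts. Its purpose is to express $\Crys(A)$ in terms of analytic tori inside an algebraic group.

\subsection{Universal vector extensions}

Let $G$ be a semiabelian variety over $\Qbar$, and let $G^\natural\to G$ be its universal extension by a vector group \cite[\S10.1]{De1}. We have $\Hom(G^\natural,\Ga)=0$. The invariant differential forms on $G^\natural$ represent $H^1_{\dR}(G)=H^1_{\dR}(G^\natural)$, so that
\[
 H(G):=\Lie G^\natural
\]
is dual to $H^1_{\dR}(G)$. The functor $H$ is exact. With $b(G)=\dim G^\natural$, we have $G^\natural[n]\simeq G[n]\simeq(\Z/n\Z)^{b(G)}$.

\begin{lemma}\label{subgroups}
Let $E'$ be a connected algebraic subgroup of $G^\natural_C$, with image $G'$ in $G_C$. Then $G'$ is a semiabelian subvariety defined over $\Qbar$. Moreover $\Lie E'\supset H(G')_C$, and $\#E'[n]=n^{b(G')}$ for all $n\geq1$.
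\end{lemma}

\begin{proof}
The torsion points of $G'$ are algebraic and Zariski dense, which gives the first claim. The kernel of $E'\to G'$ is a vector group. This gives the count of torsion points, and also a homomorphism $G'^\natural_C\to E'$ over $G'$. Its composite with $E'\subset G^\natural_C$ is the functorial map, because the two differ by a homomorphism from $G'^\natural_C$ to a vector group.
\end{proof}

\subsection{Vanishing cycles and monodromy}

\begin{definition}
A \emph{vanishing cycle} of $G$ is a homomorphism of rigid analytic groups $\lambda:\mathbb G_{m,C}^{\an}\to G_C^{\an}$. The group of vanishing cycles is denoted by $\Lambda(G)$.
\end{definition}

The units on $\Gm^{\an}$ are the monomials, so for a torus $\Lambda$ is the cocharacter group. For an abelian variety $A$, Raynaud's uniformization \cite{BL} presents $A_K^{\an}$ as the quotient of $\widetilde A_K^{\an}$ by a lattice $Y$. Here $\widetilde A$ is an extension of an abelian scheme $B$ by a split torus $T$ of dimension $t$. A vanishing cycle lifts uniquely to $\widetilde A$, since the Berkovich space of $\Gm$ is simply connected. Its projection to $B$ is constant \cite{Ch}: the special fiber of $B$ contains no rational curve, and bounded functions on $\Gm^{\an}$ are constant. Thus $\Lambda(A)$ is the cocharacter group of $T$, and its elements are defined over $K$.

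\begin{lemma}\label{cycles}
\leavevmode
\begin{enumerate}[(i)]
\item Every $\lambda\in\Lambda(G)$ lifts uniquely to an analytic homomorphism $\lambda^\natural:\Gm\to G^\natural$.
\item The group $\Lambda(G)$ is free of finite rank, and $\lambda\mapsto d\lambda:=(\Lie\lambda^\natural)(u\,\partial/\partial u)$ induces an injection $\Lambda(G)\otimes C\to H(G)_C$.
\item For a subgroup $\Lambda'\subset\Lambda(G)$ and a semiabelian subvariety $G'\subset G$, we have $\Lambda'_C\cap H(G')_C=(\Lambda'\cap\Lambda(G'))_C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $H^1(\Gm^{\an},\sO)=0$, there is an analytic map $\sigma$ lifting $\lambda$. The Laurent series $f(u,u')=\sigma(u)+\sigma(u')-\sigma(uu')$ takes values in a vector group and satisfies
\[
 f(u,u')+f(uu',u'')=f(u,u'u'')+f(u',u'').
\]
Let $e(u)$ be the constant term of $f(u,u'')$ with respect to $u''$. Taking constant terms gives $f(u,u')=e(u)+e(u')-e(uu')$, so $\sigma-e$ is a homomorphism. It is the only lift, because a Laurent series $e$ with $e(uu')=e(u)+e(u')$ is zero. This proves (i).

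For a torus or an abelian variety, the description above shows that $\Lambda(G)$ is a lattice and that $\Lambda(G)\otimes C$ injects into $\Lie G_C$. Both $\Lambda$ and $\Lie$ are left exact, so the same holds for every $G$. This implies (ii). Applying (ii) to $G/G'$ gives (iii).
\end{proof}

For $\lambda\in\Lambda(G)$ and $\eta\in H^1_{\dR}(G)$, the \emph{period} $\langle\lambda,\eta\rangle$ is the value of $\eta$ on $d\lambda$. Equivalently, $\lambda^*\eta$ is the class of $\langle\lambda,\eta\rangle\,du/u$. For an abelian variety the proof of (i) can be carried out over $K$, so the periods lie in $\Qpbar$.

\begin{proposition}[{\cite[Chapters I and II]{CI}}]\label{monodromy}
Under the de Rham comparison isomorphism, Fontaine's monodromy operator on $H^1_{\dR}(A_K)$ is, up to sign, the composite
\[
 H^1_{\dR}(A_K)\twoheadrightarrow H^1_{\dR}(T_K)\overset{\sim}\longrightarrow\Hom(Y,K)\hookrightarrow H^1_{\dR}(A_K).
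\]
The first map is pullback, and the second is given by the monodromy pairing. In particular, $\Crys(A)=\ker N$ is the annihilator of $\Lambda(A)$.
\end{proposition}

We have $N^2=0$. The operator $N$ acts as a derivation on $H^*_{\dR}(A)_p$ and kills divisor classes. It is therefore skew for the symplectic form of a polarization, and $\im N$ is the orthogonal of $\ker N$. Consequently,
\begin{equation}\label{eq:polarization}
 \text{a polarization gives an isomorphism } H^1_{\dR}(A)\simeq H(A) \text{ taking } \im N \text{ to } \Lambda(A)\otimes\Qpbar.
\end{equation}

\section{Heights, growth, and a transcendence criterion}\label{sec:tools}

In this section we prepare the estimates needed in Section \ref{sec:jets}. Fix a nonzero semiabelian variety $G$ over $\Qbar$ and a prime $\ell$. Put $E=G^\natural$ and $b=b(G)$.

\subsection{A projective embedding}\label{embedding}

The group $E$ is an extension of an abelian variety by a product of copies of $\Ga$ and $\Gm$. Compactifying each factor to $\mathbb P^1$ gives Serre's compactification $\overline E$ \cite{Se}. Multiplication by any $n\geq1$ extends to $\overline E$. The boundary is the sum of a divisor $Z_0$, coming from the additive factors, and a divisor $Z_1$, coming from the multiplicative ones. They satisfy $[n]^*Z_j=n^jZ_j$. Let $Z_2$ be the pullback of a sufficiently ample symmetric divisor on the abelian quotient. Then $[n]^*Z_2\sim n^2Z_2$, and $Z_0+Z_1+Z_2$ is ample.

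Let $\sL$ be a multiple of $Z_0+Z_1+Z_2$, so large that it gives a projectively normal embedding $\overline E\subset\mathbb P^r$ and that $\sL(-Z_0-Z_1)$ is globally generated. Choose the coordinates $X_0,\dots,X_r$ so that $X_0,\dots,X_{r'}$ form a basis of the sections vanishing on the boundary, and so that $X_0$ does not vanish at the origin. Then $E$ is the union of the affine varieties $\overline E\cap\{X_i\neq0\}$ with $i\leq r'$. For $x\in E(C)$, put
\[
 \nu(x)=\log\max_{j\leq r}|X_j(x)|-\log\max_{i\leq r'}|X_i(x)|.
\]

\begin{lemma}\label{torsion}
For $n\geq1$ and $x\in E[\ell^n]$, we have $h(x)\leq cn$ and $\nu(x)\leq cn$.
\end{lemma}

\begin{proof}
By functoriality of heights \cite[Chapter 2]{BG}, we may write $h=h_0+h_1+h_2$ with $h_j(\ell x)=\ell^jh_j(x)+O(1)$. Hence $|h_j(x)|_\infty\leq|h_j(\ell x)|_\infty+c$, and we iterate $n$ times. The function $\nu$ is a local height for $Z_0+Z_1$. So $\nu=\nu_0+\nu_1$ with $\nu_j(\ell x)=\ell^j\nu_j(x)+O(1)$, and the same argument applies.
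\end{proof}

Let $k\geq2$. The sum morphism $E^k\to\mathbb P^r$ is given locally by multihomogeneous forms. So there is a finite set $\sA_k$ of $(r+1)$-tuples $\bA$ of such forms with two properties. At each point of $E^k$, every tuple is either zero or a system of coordinates of the sum; and at each point some tuple is nonzero. By the Nullstellensatz, a power of each product $X_{i_1}^{(1)}\cdots X_{i_k}^{(k)}$ with all $i_j\leq r'$ lies in the ideal generated by these forms and the equations of $\overline E^k$. Therefore, if $\bx_j$ is a coordinate vector of norm $1$ for $x_j\in E(C)$, then
\begin{equation}\label{eq:addition}
 \max_{\bA\in\sA_k}\log\|\bA(\bx_1,\dots,\bx_k)\|\geq-c\Big(1+\sum_j\nu(x_j)\Big).
\end{equation}

\begin{lemma}\label{growth}
Let $\lambda\in\Lambda(G)$. There is a tuple $\bff=(f_0,\dots,f_r)$ of Laurent series, convergent on $C^\times$ and without common zero, that gives projective coordinates of $\lambda^\natural$. It satisfies
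\[
 \log\|\bff(u)\|\leq c\big(1+(\log|u|)^2\big)\ \text{ for all }u,\qquad\|\bff(u)\|\geq c^{-1}\ \text{ for }|u|=1.
\]
\end{lemma}

\begin{proof}
Let $f_0=\prod_{|\alpha|\geq1}(1-u/\alpha)\prod_{|\alpha|<1}(1-\alpha/u)$, where $\alpha$ runs, with multiplicity, over the pullback of the divisor $X_0=0$. The product converges, because a closed annulus contains only finitely many $\alpha$. Put $f_j=f_0\cdot(X_j/X_0)\circ\lambda^\natural$. These series have no common zero. They generate the unit ideal on the affinoid $|u|=1$, which gives the lower bound.

The divisor $4\sL-[2]^*\sL$ is linearly equivalent to an effective divisor supported on the boundary. By projective normality, $[2]$ is therefore given by a tuple $\mathbf Q$ of quartic forms with no common zero on $E$. The tuples $\mathbf Q(\bff(u))$ and $\bff(u^2)$ have no zeros and define the same map, so they differ by a monomial factor. Let $\phi(y)$ be the logarithm of the Gauss norm of $\bff$ at radius $e^y$. We obtain
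\[
 \phi(2y)\leq4\phi(y)+c_0(1+|y|_\infty)
\]
for some $c_0>0$. The continuous function $\psi(y)=\phi(y)+c_0(1+|y|_\infty)$ then satisfies $\psi(2y)\leq4\psi(y)$. Hence $\psi(y)\leq c(1+y^2)$.
\end{proof}

We use Philippon's zero estimate in the following special case.

\begin{theorem}[{\cite[Th\'eor\`eme 2.1]{Ph}}]\label{philippon}
Let $W\subset\Lie E_C$ be a subspace, let $\Sigma\subset E(C)$ be a finite subgroup, and let $S,D\geq1$ be integers. Suppose that a form of degree $D$, not identically zero on $E$, vanishes to order greater than $bS$ along $W$ at every point of $\Sigma$. Then there is a connected algebraic subgroup $E'\neq E_C$ such that
\[
 S^{\dim W/(W\cap\Lie E')}\cdot\#\big(\Sigma/(\Sigma\cap E')\big)\leq c\,D^{\dim E/E'},
\]
where $c$ depends only on $E$ and its embedding.
\end{theorem}

\subsection{A criterion with multiplicities}

The next result is Liouville's inequality when $\theta=0$. When $\theta=1$, it is a $p$-adic variant of the criterion of Laurent and Roy \cite{LR}, and we give a full proof.

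\begin{proposition}\label{criterion}
Let $\tau\in\Qpbar$ be either $0$ or a transcendental number with $|\tau|\leq1$, and put $\theta=0$ or $\theta=1$ accordingly. Let $\bw$ be a finite tuple of elements of $\Qpbar$ that are integral over $\Z[\tau]$, and let $F\subset\Qbar$ be a number field. Let $1\leq\delta_n\leq\eta_n$ be nondecreasing unbounded sequences such that $\delta_{n+1}/\delta_n$ and $\eta_{n+1}/\eta_n$ are bounded. Let $m_n\geq1$ and $\Pi_n$ be real numbers with $\Pi_n/(\delta_n^\theta\eta_n)\to\infty$. Then there is no sequence of polynomials $\Psi_n\in F[\bY]$ such that, for all large $n$,
\begin{enumerate}[(i)]
\item $\Psi_n(\bw)\neq0$, $\deg\Psi_n\leq m_n\delta_n$ and $h(\Psi_n)\leq m_n\eta_n$;
\item $|\Psi_n(\by)|\leq e^{-m_n\Pi_n}$ for every $C$-point $\by$ with $\|\by-\bw\|\leq e^{-\Pi_n}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose such a sequence exists. If $\theta=0$, then $\Psi_n(\bw)$ is a nonzero element of a fixed number field, of height at most $cm_n\eta_n$. Hence $\Pi_n\leq c\eta_n$, a contradiction. Assume from now on that $\theta=1$.

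\emph{Reduction to one variable.} Let $k=F(\tau,\bw)$. Choose a positive integer $q_n\leq e^{cm_n\eta_n}$ such that $q_n\Psi_n$ has integral coefficients. The norm of $q_n\Psi_n(\bw)$ from $k$ to $\Q(\tau)$ equals $P_n(\tau)$ for a nonzero $P_n\in\Z[X]$. If $x$ is a transcendental element of $\mathbb C$ or of $C$, then $P_n(x)$ is the product of the images of $q_n\Psi_n(\bw)$ under the embeddings of $k$ that send $\tau$ to $x$.

Over $\mathbb C$, the images of the coordinates of $\bw$ are bounded by $(2+|x|_\infty)^c$. So $|P_n(x)|_\infty\leq e^{cm_n\eta_n}(2+|x|_\infty)^{cm_n\delta_n}$. It follows that $\deg P_n\leq cm_n\delta_n$ and $\log M(P_n)\leq cm_n\eta_n$, where $M$ is the Mahler measure.

Over $C$, let $x$ be close to $\tau$. By the implicit function theorem, one of the embeddings is the identity on $F$ and moves $\bw$ by at most $c|x-\tau|$. The other embeddings contribute factors of absolute value at most $1$, by integrality. So for large $n$ we have $|P_n(x)|\leq e^{-m_n\Pi_n}$ whenever $|x-\tau|\leq e^{-2\Pi_n}$; by continuity this holds for algebraic $x$ too.

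Now halve $m_n$, double $\Pi_n$, and multiply $\delta_n$ and $\eta_n$ by a constant. Write $\|\cdot\|_\varrho$ for the supremum norm on the disc $|x-\tau|\leq\varrho$. We obtain
\begin{equation}\label{eq:one-variable}
 \deg P_n\leq m_n\delta_n,\qquad\log M(P_n)\leq m_n\eta_n,\qquad\|P_n\|_\varrho\leq\varrho^{m_n}\quad(e^{-\Pi_n}\leq\varrho\leq1).
\end{equation}
Indeed, the last inequality holds at both ends of the interval, and $\log\|P_n\|_\varrho$ is convex in $\log\varrho$.

\emph{An irreducible polynomial of the right size.} For nonzero $Q\in\Z[X]$, put
\[
 \sigma_n(Q)=\frac{\deg Q}{\delta_n}+\frac{\log M(Q)}{\eta_n}.
\]
This is nonnegative and additive in $Q$. Fix $c_0$ with $\sigma_{n-1}\leq c_0\sigma_n$ for all $n$. Let $f=[\Qp(\tau):\Qp]$ and $B=22f+2c_0$. Apply the box principle, in the ring of integers of $\Qp(\tau)$, to the values at $\tau$ of the polynomials of degree at most $B\delta_n$ with coefficients between $0$ and $e^{B\eta_n}$. For large $n$ we find $Q\neq0$ with $\sigma_n(Q)\leq3B$ and
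\[
 -\log|Q(\tau)|\geq B^2\delta_n\eta_n/f-\log p\geq21B\,\delta_n\eta_n.
\]
By additivity, some irreducible factor of $Q$ in $\Z[X]$, which we again call $Q$, satisfies
\begin{equation}\label{eq:Q}
 \sigma_n(Q)\leq3B,\qquad-\log|Q(\tau)|\geq7\,\delta_n\eta_n\,\sigma_n(Q).
\end{equation}
The second inequality fails for a prime number, so $Q$ is not constant. A given nonconstant $Q$ satisfies it for only finitely many $n$, so infinitely many different $Q$ occur.

For each such $Q$, replace $n$ by the least index with $\sigma_n(Q)\leq3B$. Then \eqref{eq:Q} still holds, since $\delta_n\eta_n\sigma_n(Q)$ is nondecreasing in $n$. For each index only finitely many polynomials have $\sigma_n\leq3B$, so the new indices are unbounded. Thus there are arbitrarily large $n$ with an irreducible $Q$ satisfying \eqref{eq:Q} and $\sigma_n(Q)\geq3B/c_0\geq4$.

\emph{The resultant.} Fix such a pair, and let $Q^j$ be the exact power of $Q$ dividing $P_n$. Since $\sigma_n(P_n)\leq2m_n$, we have $j\leq m_n/2$. The polynomial $P^*=P_n^{(j)}/j!$ has integer coefficients and is prime to $Q$. The sum of the complex absolute values of its coefficients is at most $4^{\deg P_n}M(P_n)\leq e^{3m_n\eta_n}$. So the nonzero integer $\Res(Q,P^*)$ satisfies
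\[
 \log|\Res(Q,P^*)|_\infty\leq m_n\delta_n\log M(Q)+3m_n\eta_n\deg Q\leq3m_n\delta_n\eta_n\,\sigma_n(Q).
\]

We now estimate it $p$-adically. By Gauss's lemma, the leading coefficient of $Q$ and its roots $\alpha$ with $|\alpha|>1$ together contribute at most $1$. For the same reason, $\prod_{|\alpha|\leq1}|\alpha-\tau|=|Q(\tau)|$. For a root with $|\alpha|\leq1$, Cauchy's inequality and \eqref{eq:one-variable} give $|P^*(\alpha)|\leq\max(|\alpha-\tau|,e^{-\Pi_n})^{m_n/2}$. Hence
\[
 |\Res(Q,P^*)|\leq\max\big(|Q(\tau)|,e^{-\Pi_n}\big)^{m_n/2}.
\]
Comparing the two estimates, we get $\min(-\log|Q(\tau)|,\Pi_n)\leq6\,\delta_n\eta_n\sigma_n(Q)$. By \eqref{eq:Q} this forces $\Pi_n\leq18B\,\delta_n\eta_n$, which is false for large $n$.
\end{proof}

\section{Jets at torsion points}\label{sec:jets}

We keep the notation of Section \ref{sec:tools}. In this section we prove Theorem \ref{intro-main}, in a sharper form, for subspaces that are evenly spread relative to the subvarieties of $G$.

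\begin{definition}
Let $W\subset H(G)_p$ be a subspace, and put $\rho(W)=\dim W/b(G)$. We call $W$ \emph{balanced} if $\dim(W\cap H(G')_p)\leq\rho(W)\,b(G')$ for every semiabelian subvariety $G'\subset G$.
\end{definition}

\begin{proposition}\label{key}
If $W$ is balanced, then every subgroup $\Lambda'\subset\Lambda(G)$ satisfies
\[
 \dim(W_C\cap\Lambda'_C)\leq\Big(\rho(W)+\frac{\theta(W)}2\Big)\rk\Lambda'.
\]
\end{proposition}

The proof occupies the rest of the section. Write $d=\dim W$, $\rho=d/b$, $\theta=\theta(W)$, $s=\rk\Lambda'$ and $a=\dim(W_C\cap\Lambda'_C)$. Suppose the inequality fails, so that $s\geq1$ and
\[
 \gamma:=\frac as-\rho-\frac\theta2>0.
\]
Then $a>0$, so $\rho>0$. Also $\theta\leq1$, because $a\leq s$. We may assume that $\Lambda'$ is saturated in $\Lambda(G)$.

\subsection{The matrix of derivatives}

Fix a basis of $H(G)$, and regard elements of $H(G)_C$ as invariant derivations on $E$. If $\theta=0$, put $\tau=0$. If $\theta=1$, choose a transcendental $\tau\in\Qpbar$ with $|\tau|\leq1$ such that $W$ is defined over the algebraic closure of $\Q(\tau)$. Choose a basis $w_1,\dots,w_d$ of $W$ whose coordinates are integral over $\Z[\tau]$, and let $\bw\in\Qpbar^{\,bd}$ be the tuple of these coordinates. Note that $\|\bw\|\leq1$.

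Let $F$ be a number field over which $E$, its embedding and the basis of $H(G)$ are defined. After enlarging $F$, we may assume that it is algebraically closed in $k=F(\tau,\bw)$.

Fix $\varepsilon$ with $0<\varepsilon<\min(\rho,s\gamma/2b)$. For a large integer $n$, put
\begin{equation}\label{eq:parameters}
 S=\ell^n,\qquad D=\lceil S^{1+\rho-\varepsilon}\rceil,\qquad R=S^{1+a/s-\gamma/2}.
\end{equation}
Then $bS\leq D$. Let $P_1,\dots,P_L$ be monomials that form a basis of the degree $D$ part of the homogeneous coordinate ring of $\overline E$. We have
\begin{equation}\label{eq:L}
 c^{-1}S^{b+d-b\varepsilon}\leq L\leq S^c.
\end{equation}

For $x\in E[S]$, let $i(x)\leq r'$ be the least index with $X_{i(x)}(x)\neq0$. Let $\xi(x)$ be the coordinate vector of $x$ normalized by $X_{i(x)}=1$. Let $\bY$ be a tuple of $bd$ variables, viewed as the coordinates of $d$ derivations $Y_1,\dots,Y_d$. For $\kappa\in\Z_{\geq0}^d$ of total degree $\deg\kappa\leq bS$, define the row vector
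\[
 J_{x,\kappa}(\bY)=\Big(Y_1^{\kappa_1}\cdots Y_d^{\kappa_d}\big(P_j/X_{i(x)}^D\big)(x)\Big)_{1\leq j\leq L}.
\]
Its entries are polynomials in $\bY$ over the field $F_n=F(E[S])$. For $\sigma\in\Gal(F_n/F)$ we have $\sigma J_{x,\kappa}=J_{\sigma x,\kappa}$. Let $J(\bY)$ be the matrix formed by all these rows.

\begin{lemma}\label{size}
The coefficients of the entries of $J_{x,\kappa}$ have $p$-adic absolute value at most $(S\|\xi(x)\|)^{cD}$. Every $L\times L$ minor of $J$ has degree at most $bSL$ and height at most $cLD\log S$.
\end{lemma}

\begin{proof}
For $i\leq r'$, each basis derivation sends each $X_j/X_i$ to a polynomial over $F$ in the functions $X_0/X_i,\dots,X_r/X_i$. Let $q$ be a common denominator for these finitely many polynomials. By induction on $\deg\kappa$, each entry of $q^{\deg\kappa}J_{x,\kappa}$ is a polynomial in $\bY$ and $\xi(x)$ with coefficients in $\sO_F$. It has degree at most $\deg\kappa$ in $\bY$, and degree at most $D+c\deg\kappa\leq cD$ in $\xi(x)$. Under any complex embedding, the sum of the absolute values of its coefficients is at most $(cD)^{\deg\kappa}$.

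The first assertion and the bound on the degree follow. For the height, expand the minor at each place, and use \eqref{eq:L} together with the bound $h(x)\leq c\log S$ of Lemma \ref{torsion}.
\end{proof}

\begin{lemma}\label{full-rank}
For large $n$, the matrix $J(\bw)$ has rank $L$.
\end{lemma}

\begin{proof}
Otherwise, Theorem \ref{philippon} applies with $\Sigma=E[S]$ and yields a subgroup $E'\neq E_C$. Let $G'$ be its image in $G$, and put $b'=b-b(G')$. By Lemma \ref{subgroups}, $\Lie E'$ contains $H(G')_C$, with some codimension $e\geq0$. So $\dim E/E'=b'-e$, and in particular $b'\geq1$. The same lemma gives $\#(\Sigma/(\Sigma\cap E'))=S^{b'}$.

Since $W$ is balanced, its image in $H(G/G')_p$ has dimension at least $\rho b'$. Hence $\dim W_C/(W_C\cap\Lie E')\geq\rho b'-e$. The zero estimate now reads $S^{(1+\rho)b'-e}\leq cD^{b'-e}$. As $S\leq D$, it implies $S^{(1+\rho)b'}\leq cD^{b'}$. This contradicts \eqref{eq:parameters} for large $n$.
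\end{proof}

\subsection{Approximation by a matrix of small rank}

The next lemma is the only place where the vanishing cycles are used.

\begin{lemma}\label{small-rank}
There are constants $c_1,c_2>0$ with the following property. Put $\Pi=R^2/(c_1D)$ and $B(x)=(S\|\xi(x)\|)^{c_2D}$. For large $n$ there is a subspace $\sV\subset C^L$ of dimension at most $L/2$ such that, whenever $\|\by-\bw\|\leq e^{-\Pi}$, every row $J_{x,\kappa}(\by)$ has norm at most $B(x)$ and lies within distance $B(x)e^{-\Pi}$ of an element of $\sV$.
\end{lemma}

\begin{proof}
By Lemma \ref{size}, for $c_2$ large we have $\|J_{x,\kappa}(\by)\|\leq B(x)$ and
\[
 \|J_{x,\kappa}(\by)-J_{x,\kappa}(\bw)\|\leq B(x)\|\by-\bw\|.
\]
So it suffices to treat $\by=\bw$.

Let $\lambda_1,\dots,\lambda_s$ be a basis of $\Lambda'$, and let $\bff_1,\dots,\bff_s$ be the tuples given by Lemma \ref{growth}. Put $\varphi(u)=\sum_j\lambda_j^\natural(u_j)$ for $u\in(C^\times)^s$. Then $\varphi$ is injective on $\mu_S^s$. Otherwise some $\lambda\in\Lambda'\smallsetminus\ell\Lambda'$ would kill $\mu_\ell$. It would then be divisible by $\ell$ in $\Lambda(G)$, although $\Lambda'$ is saturated. Choose a set $\Sigma'$ of representatives for $E[S]/\varphi(\mu_S^s)$; it has $S^{b-s}$ elements.

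Choose a complement $W'$ of $W_C\cap\Lambda'_C$ in $W_C$, with coordinates $z'=(z'_1,\dots,z'_{d-a})$. On a small closed polydisc in $W'$, the exponential map of $E$ has projective coordinates $\mathbf e(z')$ given by convergent power series, with $e_0=1$.

\emph{Definition of $\sV$.} Let $x'\in\Sigma'$, with coordinate vector $\bx'$ of norm $1$, and let $\bA\in\sA_{s+2}$. Put
\[
 \Phi(u,z')=\bA\big(\bx',\bff_1(u_1),\dots,\bff_s(u_s),\mathbf e(z')\big).
\]
Wherever it is nonzero, this is a coordinate vector of $x'+\varphi(u)+\exp z'$. Expand
\begin{equation}\label{eq:expansion}
 \big(P_j(\Phi(u,z'))\big)_{1\leq j\leq L}=\sum_{m\in\Z^s}\ \sum_{\kappa'}v_{m,\kappa'}\,u^mz'^{\kappa'},\qquad v_{m,\kappa'}\in C^L.
\end{equation}
By Lemma \ref{growth}, the left side has norm at most $\exp(cD(1+y\cdot y))$ when $|u_j|=e^{y_j}$ for all $j$ and $z'$ lies in the polydisc. Apply Cauchy's inequality, letting $y$ tend to $m/2cD$. For a suitable $c_1$ we get
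\begin{equation}\label{eq:decay}
 \log\|v_{m,\kappa'}\|\leq cD-\frac{m\cdot m}{c_1D}\qquad(\deg\kappa'\leq bS).
\end{equation}
Let $\sV$ be the span of the vectors $v_{m,\kappa'}$ with $m\cdot m\leq R^2$ and $\deg\kappa'\leq bS$, taken over all $x'$ and all $\bA$. Then
\[
 \dim\sV\leq c\,S^{b-s}R^sS^{d-a}=c\,S^{b+d-s\gamma/2}.
\]
By \eqref{eq:L} and the choice of $\varepsilon$, this is at most $L/2$ for large $n$.

\emph{The rows are close to $\sV$.} Let $x\in E[S]$ and $i=i(x)$. Write $x=x'+\varphi(\zeta)$ with $x'\in\Sigma'$ and $\zeta\in\mu_S^s$. The points $x'$ and $\lambda_j^\natural(\zeta_j)$ lie in $E[S]$. By \eqref{eq:addition} and Lemmas \ref{torsion} and \ref{growth}, we can therefore choose $\bA$ with $\|\Phi(\zeta,0)\|\geq S^{-c}$.

For $z\in C^d$, write
\[
 \sum_{j=1}^d z_jw_j=\sum_{j=1}^sl_j(z)\,d\lambda_j+z'(z),
\]
where $l=(l_1,\dots,l_s):C^d\to C^s$ and $z':C^d\to W'$ are fixed linear maps. Put
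\[
 \Phi^*(z)=\Phi\big(\zeta_1e^{l_1(z)},\dots,\zeta_se^{l_s(z)},z'(z)\big).
\]
For small $z$, this is a coordinate vector of $x+\exp(\sum z_jw_j)$. By \eqref{eq:expansion}, the row $J_{x,\kappa}(\bw)$ is thus the derivative of order $\kappa$ at $z=0$ of
\begin{equation}\label{eq:row}
 \sum_{m,\kappa'}v_{m,\kappa'}\,g_{m,\kappa'}(z),\qquad g_{m,\kappa'}(z)=\Phi_i^*(z)^{-D}\,\zeta^me^{m\cdot l(z)}\,z'(z)^{\kappa'}.
\end{equation}

There is a polydisc, independent of $n$ and $x$, on which $\Phi^*$ is bounded by a constant and on which $z'(z)$ and all the $e^{m\cdot l(z)}$ are bounded by $1$. Moreover,
\[
 |\Phi_i^*(0)|=\|\Phi(\zeta,0)\|/\|\xi(x)\|\geq S^{-c}/\|\xi(x)\|.
\]
Hence $|\Phi_i^*|$ is constant on a polydisc of radius $(S\|\xi(x)\|)^{-c}$. By Cauchy's inequality on this polydisc, the derivatives of $g_{m,\kappa'}$ at $0$ of order at most $bS$ are bounded by $(S\|\xi(x)\|)^{cD}$, uniformly in $m$ and $\kappa'$. They vanish if $\deg\kappa'>bS$.

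The terms of \eqref{eq:row} with $m\cdot m\leq R^2$ therefore contribute an element of $\sV$ to $J_{x,\kappa}(\bw)$. By \eqref{eq:decay}, the other terms contribute a vector of norm at most $B(x)e^{-\Pi}$, provided $c_2$ is large.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

By Lemma \ref{full-rank}, there is an $L\times L$ minor $\Delta\in F_n[\bY]$ of $J$ with $\Delta(\bw)\neq0$. Let $x_1,\dots,x_L$ be the torsion points attached to its rows, listed with repetition. Put
\[
 \Psi_n=\prod_{\sigma\in\Gal(F_n/F)}\sigma\Delta\in F[\bY],\qquad m_n=\tfrac13[F_n:F]\,L.
\]
Since $F$ is algebraically closed in $k$, each $\sigma$ extends to an automorphism of $kF_n$ over $k$. Hence $\Psi_n(\bw)\neq0$. By Lemma \ref{size}, there is a constant $c_3\geq1$ such that condition (i) of Proposition \ref{criterion} holds with
\[
 \delta_n=c_3S,\qquad\eta_n=c_3D\log S.
\]
Let $\Pi_n=\Pi$. By \eqref{eq:parameters},
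\begin{equation}\label{eq:gain}
 \frac{\Pi_n}{\delta_n^\theta\eta_n}\geq\frac{(R/D)^2}{c\,S^\theta\log S}\geq\frac{S^{\gamma+2\varepsilon}}{c\log S}\longrightarrow\infty.
\end{equation}

It remains to check condition (ii). Let $\|\by-\bw\|\leq e^{-\Pi}$. Each $\sigma\Delta$ is again a minor of $J$, with rows attached to $\sigma x_1,\dots,\sigma x_L$. Use Lemma \ref{small-rank} to write each row as the sum of an element of $\sV$ and a small error, and expand by multilinearity. A term with more than $L/2$ rows in $\sV$ is zero. Therefore
\[
 |(\sigma\Delta)(\by)|\leq e^{-\Pi L/2}\prod_{j=1}^LB(\sigma x_j).
\]
By Lemma \ref{torsion}, $\sum_\sigma\log\|\xi(\sigma x_j)\|\leq[F_n:\Q]\,h(x_j)\leq c\,[F_n:F]\log S$. Taking the product over $\sigma$ and using \eqref{eq:gain}, we find for large $n$ that
\[
 \log|\Psi_n(\by)|\leq-\tfrac32m_n\Pi_n+c\,m_nD\log S\leq-m_n\Pi_n.
\]
This contradicts Proposition \ref{criterion}. \qed

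\section{Results on semistable abelian varieties}

We keep the notation of Section \ref{notation}. We first remove the hypothesis that $W$ is balanced, and then return to the monodromy operator.

\subsection{The main inequality and algebraic independence}

\begin{theorem}\label{thm-main}
Let $G$ be a semiabelian variety over $\Qbar$, and let $\Lambda'\subset\Lambda(G)$ be a subgroup. Suppose that $\rk(\Lambda'\cap\Lambda(G'))\leq\mu\,b(G')$ for all semiabelian subvarieties $G'\subset G$. Then every subspace $W\subset H(G)_p$ satisfies
\[
 \dim(W_C\cap\Lambda'_C)\leq\mu\dim W+\frac{\theta(W)}2\rk\Lambda'.
\]
\end{theorem}

\begin{proof}
We may assume $G\neq0$. Choose a semiabelian subvariety $G_1\neq0$ that maximizes $\dim(W\cap H(G_1)_p)/b(G_1)$. Repeat this with $G/G_1$ and the image of $W$, and continue. We obtain a chain $0=G_0\subset G_1\subset\dots\subset G_e=G$.

Let $W_i$ be the image of $W\cap H(G_i)_p$ in $H(G_i/G_{i-1})_p$, and put $\rho_i=\rho(W_i)$ and $\rho_{e+1}=0$. By maximality, each $W_i$ is balanced, and $\rho_1\geq\dots\geq\rho_e\geq\rho_{e+1}$. Also $\theta(W_i)\leq\theta(W)$.

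Let $\Lambda'_i$ be the image of $\Lambda'\cap\Lambda(G_i)$ in $\Lambda(G_i/G_{i-1})$. By Lemma \ref{cycles}(iii), the $i$-th graded piece of $W_C\cap\Lambda'_C$ is contained in $W_{i,C}\cap\Lambda'_{i,C}$. Proposition \ref{key} therefore gives
\[
 \dim(W_C\cap\Lambda'_C)\leq\sum_i\rho_i\rk\Lambda'_i+\frac{\theta(W)}2\rk\Lambda'.
\]
Summation by parts finishes the proof:
\begin{align*}
 \sum_i\rho_i\rk\Lambda'_i&=\sum_i(\rho_i-\rho_{i+1})\rk(\Lambda'\cap\Lambda(G_i))\\
 &\leq\mu\sum_i(\rho_i-\rho_{i+1})\,b(G_i)=\mu\dim W.\qedhere
\end{align*}
\end{proof}

\begin{corollary}\label{cor-one-cycle}
Let $\lambda\in\Lambda(G)$ be a nonzero vanishing cycle that factors through no proper semiabelian subvariety. Let $\Qbar\subset k\subset\Qpbar$ be a field of transcendence degree $\theta\leq1$. Then the periods of $\lambda$ span a $k$-vector space of dimension at least $(1-\theta/2)\,b(G)$.
\end{corollary}

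\begin{proof}
If the span has dimension $d$, then the vector $d\lambda$ lies in $W_C$ for a $d$-dimensional subspace $W$ defined over $k$. Apply Theorem \ref{thm-main} with $\Lambda'=\Z\lambda$ and $\mu=1/b(G)$.
\end{proof}

\begin{corollary}\label{cor-independence}
Let $A$ be simple of dimension $g$, let $\lambda\in\Lambda(A)$ be nonzero, and let $\eta_0,\dots,\eta_g\in H^1_{\dR}(A)$ be linearly independent. Then two of the periods $\langle\lambda,\eta_0\rangle,\dots,\langle\lambda,\eta_g\rangle$ are algebraically independent.
\end{corollary}

\begin{proof}
Otherwise they generate over $\Qbar$ a field $k\subset\Qpbar$ of transcendence degree at most one. The cycle $(\mathrm{id},\lambda)$ of $\Gm\times A$ factors through no proper semiabelian subvariety. The $k$-span of its periods is generated by $1$ and $g-1$ further periods. This contradicts Corollary \ref{cor-one-cycle}, since $g<(2g+1)/2$.
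\end{proof}

\begin{remark}
Over $\mathbb C$, Vasil'ev and Grinspan (see \cite{Gr}) find two algebraically independent numbers among the periods of $g+1$ classes along all $2g$ basic cycles. Corollary \ref{cor-independence} needs only one cycle.
\end{remark}

\subsection{The maximal crystalline subspace and the monodromy filtration}

\begin{theorem}\label{thm-rank}
Let $A$ be a simple abelian variety over $\Qbar$, of dimension $g$ and toric rank $t$. Every subspace $U\subset H^1_{\dR}(A)_p$ satisfies
\[
 \dim N(U)\geq t\Big(\frac{\dim U}{2g}-\frac{\theta(U)}2\Big),\qquad
 \dim(U\cap\im N)\leq t\Big(\frac{\dim U}{2g}+\frac{\theta(U)}2\Big).
\]
\end{theorem}

\begin{proof}
Since $A$ is simple, Theorem \ref{thm-main} applies to $\Lambda'=\Lambda(A)$ with $\mu=t/2g$. The second inequality follows from this and \eqref{eq:polarization}.

For the first, let $W\subset H(A)_p$ be the annihilator of $U$. Then $\theta(W)=\theta(U)$ and $\dim W=2g-\dim U$. By Proposition \ref{monodromy}, $\dim N(U)$ is the rank of the pairing between $U$ and $\Lambda(A)$. This rank equals $t-\dim(W_C\cap\Lambda(A)_C)$, and Theorem \ref{thm-main} gives the bound.
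\end{proof}

\begin{remark}\label{sharp}
Let $M\subset\End(A)\otimes\Q$ be a number field containing the identity. Both $H^1_{\dR}(A)_p$ and $\Lambda(A)\otimes\Qpbar$ are free over $M\otimes\Qpbar$. So both inequalities are equalities when $U$ is a sum of eigenspaces of $M$.
\end{remark}

\begin{corollary}\label{cor-trdeg}
If $A$ is simple and $t>0$, then $\theta(\Crys(A))\geq2-t/g$. In particular, $\theta(\Crys(A))\geq2$ if $0<t<g$.
\end{corollary}

\begin{proof}
Take $U=\Crys(A)$, which has dimension $2g-t$ and is killed by $N$.
\end{proof}

Let $V$ be a finite-dimensional $\Qbar$-vector space with a finite increasing filtration $M_\bullet$ of $V_p$. For a $\Qbar$-subspace $U\subset V$, put
\[
 w(U)=\sum_jj\dim\gr_j^M(U_p).
\]
We call $V$ \emph{semistable of slope zero} if $w(V)=0$ and $w(U)\geq0$ for all $U$. This property passes to direct sums and to direct summands. It also passes to tensor products, by the theorem of Faltings--W\"ustholz and Totaro \cite{FW,To}; see \cite[Theorem 1.2.1]{DOR} for filtrations defined over an arbitrary extension field in characteristic zero.

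\begin{theorem}\label{thm-semistable}
Let $A$ be any abelian variety over $\Qbar$, and let $n\geq0$. Then $H^n_{\dR}(A)$, with the monodromy filtration of $N$ centered at $0$, is semistable of slope zero. In particular, no nonzero element of $H^n_{\dR}(A)$ lies in $M_{-1}$, and none lies in $\ker N\cap\im N$.
\end{theorem}

\begin{proof}
For $n=1$ the filtration is given by $M_{-1}=\im N$ and $M_0=\ker N$. So
\[
 w(U)=\dim N(U_p)-\dim(U_p\cap\im N).
\]
This is zero for $U=H^1_{\dR}(A)$. If $A$ is simple, it is nonnegative for all $U$ by Theorem \ref{thm-rank}. In general $A$ is isogenous to a product of simple varieties, and we take a direct sum.

The monodromy filtration of a tensor product is the tensor product of the monodromy filtrations \cite[1.6.9]{De2}. Hence $H^1_{\dR}(A)^{\otimes n}$ is semistable of slope zero, and so is its direct summand $H^n_{\dR}(A)$. The last assertion follows by taking $U$ to be a line, since $\ker N\cap\im N\subset M_{-1}$.
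\end{proof}

\begin{theorem}\label{thm-lefschetz}
Let $A$ be a simple abelian variety over $\Qbar$, of dimension $g$ and toric rank $t$.
\begin{enumerate}[(i)]
\item Let $U\subset H^1_{\dR}(A)$ be a $\Qbar$-subspace such that $U_p$ is stable under $N$. Then $N$ has rank exactly $(t/2g)\dim U$ on $U_p$. In particular, $2g/\gcd(t,2g)$ divides $\dim U$.
\item Suppose $\gcd(t,2g)=1$, and let $n\geq1$. A class in $H^2_{\dR}(A^n)$ is killed by $N$ if and only if it is a $\Qbar$-linear combination of divisor classes.
\end{enumerate}
\end{theorem}

\begin{proof}
In (i) we have $N(U_p)\subset U_p\cap\im N$, so both inequalities of Theorem \ref{thm-rank} are equalities.

For (ii), divisor classes are killed by $N$, so we need only prove the converse. Let $f$ be a $\Qbar$-linear endomorphism of $H^1_{\dR}(A)$ that commutes with $N$. By (i), a nonzero eigenspace of $f$ is the whole space, so $f$ is a scalar. A polarization identifies $\End H^1_{\dR}(A)$ with $H^1_{\dR}(A)^{\otimes2}$, compatibly with $N$. Thus the elements of $H^1_{\dR}(A)^{\otimes2}$ killed by $N$ form a line.

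By the K\"unneth formula, $H^2_{\dR}(A^n)$ is an $N$-equivariant direct sum of copies of $\bigwedge^2H^1_{\dR}(A)$ and of $H^1_{\dR}(A)^{\otimes2}$. In each summand, the classes killed by $N$ form at most a line. Let $\Theta$ be an ample divisor on $A$. In a summand of the first kind, this line is spanned by the class of $\Theta$. In a summand of the second kind, it is spanned by the class of $m^*\Theta-\mathrm{pr}_1^*\Theta-\mathrm{pr}_2^*\Theta$ on $A\times A$, where $m$ is the group law.
\end{proof}

\end{document}
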